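# Coherence of the cohomology of stacks of shtukas over the stack of Langlands parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** A construction of Drinfeld assembles the compactly supported cohomology groups of all stacks of shtukas of a given level into a quasi-coherent sheaf on the stack of global Langlands parameters. We prove that this sheaf is coherent in each degree, for every split semisimple group, every level and every curve of genus at least two. We also prove, in every genus, that it vanishes in sufficiently negative degrees.

## Introduction

Fix a curve $X$ of genus $g$ over $\mathbb F_q$, smooth, projective and geometrically connected. Fix a split connected semisimple group $G$ and a finite subscheme $N\subset X$. The characteristic and the multiplicities of $N$ are arbitrary. Our coefficients are $E=\overline{\mathbb Q}_\ell$, with $\ell\nmid q$. We write $\widehat G$ for the dual group and $\bar G$ for its adjoint quotient. We write $\Gamma$ for the Weil group of $X\smallsetminus N$ and $\pi\subset\Gamma$ for the geometric fundamental group.

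For a finite set $I$ and a representation $W$ of $\widehat G^I$, let $H^j_{I,W}$ be the compactly supported intersection cohomology of the stack of $G$-shtukas of level $N$. The middle degree is $j=0$. Xue [X1, Theorem 2] proved that $H^j_{I,W}$ is of finite type over the Hecke algebra $\mathscr H_u$ at any place $u\notin N$.

That theorem treats one $W$ at a time. Following Drinfeld, one can treat them together by forming
$$M^j:=\bigoplus_{W\in\operatorname{Irr}\widehat G}H^j_{\{0\},W}\otimes W^*.$$
This is a $\widehat G$-equivariant module over the ring $\mathscr A$ of functions on the scheme of homomorphisms $\Gamma\to\widehat G$, and $H^j_{I,W}=(M^j\otimes W)^{\widehat G}$. Thus $M^j$ is a quasi-coherent sheaf on the stack of Langlands parameters. It decomposes as $M^j=\bigoplus_\sigma M^j_\sigma$, where $\sigma$ runs through the conjugacy classes of semisimple homomorphisms $\pi\to\bar G$ (see 2.1.2). The summands live on disjoint open and closed substacks. Our main result is that the sheaf is coherent.

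**Theorem 1.** *Suppose that $g\ge2$. For every $j$ and every $\sigma$, the $\mathscr A$-module $M^j_\sigma$ is of finite type.*

Concretely, finitely many classes generate the $\sigma$-parts of all the groups $H^j_{I,W}$ under creation operators, annihilation operators and the action of the Weil group. One ingredient, valid in every genus, is the following.

**Theorem 2.** *There is a constant $c=c(X,G,N)$ such that $H^j_{I,W}=0$ for all $j<-c$, all $I$ and all $W$.*

The evident lower bound is minus the dimension of the stack, which grows with $W$.

**Corollary 3.** *Suppose that $g\geq 2$, and fix $j$.*

(i) *For every parameter $\rho:\Gamma\to\widehat G(E)$, the fibre $\mathfrak A^j_\rho$ of $M^j$ at $\rho$ is a finite dimensional representation of the centralizer $S_\rho$. If $\rho$ is semisimple, there are surjections $H^j_{I,W}\to(\mathfrak A^j_\rho\otimes W_{\rho^I})^{S_\rho}$, compatible with $\Gamma^I$ and with fusion.*

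(ii) *For every $\sigma$, one ideal of finite codimension of $\mathscr H_u$ kills the Hecke-finite classes in the $\sigma$-parts of all the $H^j_{I,W}$.*

The closest earlier results are these.

1. V. Lafforgue and Zhu [LZ] constructed finite dimensional spaces $\mathfrak A_\rho$ for the cuspidal cohomology above *elliptic* parameters. There the centralizer is finite, so finitely many $W$ suffice.
2. For $N=\emptyset$, and under hypotheses on the characteristic, the sheaf can be described by the geometric Langlands correspondence [AGKRRV2, GR].
3. For general $N$, Zhu [Zh, §4.7] conjectured a description by $!$-pullback of coherent sheaves on stacks of local parameters. Coherence and boundedness below are the finiteness properties which this description predicts.

Theorem 1 treats all parameters at all levels, and uses neither a local nor a geometric Langlands correspondence. We do not prove Zhu's formula, we do not show that only finitely many $\sigma$ occur, and our proof of Theorem 1 does not cover $g\leq1$.

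The proof concerns sheaves on $\operatorname{Bun}_{G,N}\times\operatorname{Bun}_{G,N}$, which we call kernels. Section 1 explains the idea in a simple case, and Section 2 contains reminders. In Section 3 we prove Theorem 2. In Section 4 we construct a quotient category of kernels on which Hecke functors are exact. In Section 5 we show that the universal Hecke eigenkernel with eigenvalue $\sigma$ has locally finite length in each degree. In Section 6 we take the trace of Frobenius.

Several ideas are borrowed. The eigenkernel is a variant of Beilinson's spectral projector [AGKRRV1]. Exactness of Hecke functors on a quotient goes back to Gaitsgory [Ga2]. For $D$-modules, Færgeman and Raskin proved exactness on the tempered quotient and its independence of the point [FR1, FR2]. Commutators supported on the diagonal, as in Lemma 2.3.3, are familiar from factorization theory; see [Li] for related formulas. The affineness of the Hecke correspondence is used in [Be], and Wakimoto sheaves are used to bound degrees in [OA]. The use of weights in Lemma 5.2.1 follows [Pr].

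## 1. Example of a one-dimensional centralizer

This section is motivation and is not used later.

**1.1.** Suppose that the centralizer of $\sigma$ is $\mathbb G_m$. Its regular representation has finite multiplicities and infinite dimension. A summand of this shape in $M^j$ would be compatible with Xue's theorem and would contradict Theorem 1.

**1.2.** The eigenkernel is graded by the characters of $\mathbb G_m$, say $K=\bigoplus K_m$. Deform $\sigma$ in two directions $t,t'$ of weights $1$ and $-1$, and put $B=E[t,t']/(tt')$. We will see that the eigenkernel is flat along this deformation. As $B$ contains each character once, the weight zero part of the deformed kernel has the constituents of *all* the $K_m$. We will also see that this weight zero part has locally finite length. Hence so does $K$.

## 2. Reminders

The cohomology at level $\emptyset$ is a direct summand of the cohomology at any other level. So we assume $N\ne\emptyset$. From now on, geometric objects are taken over $\overline{\mathbb F}_q$.

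Fix $y\in X\smallsetminus N$. Let $U$ be the complement in $X$ of $N$ and of the Frobenius orbit of $y$, and fix $x_0\in U$. We replace $\Gamma$ and $\pi$ by the groups of $(U,x_0)$, which does not affect the theorems. We put $V=\operatorname{Lie}\widehat G$, identified with its dual by the Killing form, and $n=\dim V$. Tate twists are omitted when they play no role.

### 2.1. Cohomology of stacks of shtukas

**2.1.1.** We use the following results.

(a) The $H^j_{I,W}$ are the fibres of ind-lisse sheaves on $(X\smallsetminus N)^I$. Monodromy and the partial Frobenius morphisms give an action of $\Gamma^I$ [X2].

(b) Each $H^j_{I,W}$ is of finite type over $\mathscr H_u$ [X1].

(c) The action of $\Gamma$ on $H^j_{\{0,1\},\mathcal O(\widehat G)\boxtimes W}\simeq M^j\otimes W$ defines, through its matrix coefficients, the action of $\mathscr A$ on $M^j$ [LZ, §6]. The Hecke operator attached to $W$ at $u$ acts as the function $\rho\mapsto\operatorname{tr}(\rho(\operatorname{Frob}_u),W)$; see [VL, §6] and [X1, §3.7]. In particular, Frobenius at $u$ on one leg satisfies its Cayley–Hamilton equation over $\mathscr H_u$.

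(d) The total Frobenius at $u$ acts locally finitely on $H^j_{I,W}$, with integral weights $\le j$ [De].

**2.1.2.** Call an equivariant $\mathscr A$-module $M$ *continuous* if every $M\otimes W$ is a union of finite dimensional continuous representations of $\pi$.

If $M$ is also of finite type, then $E[\pi]$ acts on $M\otimes W$ through a finite dimensional quotient, as one checks on generators. Taking $W$ faithful, we see that $\mathscr A$ acts through an algebra of finite type. So $M$ is Noetherian.

The homomorphisms $\pi\to\bar G\subset GL(V)$ which factor through a given finite dimensional quotient of $E[\pi]$ form an affine scheme of finite type. It has finitely many closed orbits, namely the semisimple ones. Hence every continuous module has a functorial decomposition $M=\bigoplus M_\sigma$.

If $M_\sigma\neq0$, then $\sigma$ is continuous and extends to $\Gamma$. To see the latter, semisimplify a point of the support and restrict to the normal subgroup $\pi$.

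### 2.2. Kernels

**2.2.1.** Let $Y=\operatorname{Bun}_{G,N}$. Its automorphism groups are unipotent, because the characteristic polynomial of an automorphism is constant on $X$ and $N\neq\emptyset$. Put $a(\mathcal E)=\dim\operatorname{Aut}\mathcal E$.

For a stack $Z$ locally of finite type, let $D(Z)$ be the stable $\infty$-category of locally constructible complexes of bounded perverse amplitude whose simple constituents come from pure perverse sheaves over finite fields. We extend functors to $\operatorname{Ind}D(Z)$ by colimits.

Convolution of kernels, defined using $\otimes$ and $\operatorname{pr}_!$, is denoted by $\star$. Its unit $\Delta$ is the $!$-image of the constant sheaf by the diagonal. A representation $W$ and a point $z\notin N$ define a Hecke kernel $W_z$. More generally, $W_x\star F$ is defined for $F$ on $Y\times T$ and $x:T\to X\smallsetminus N$. We write $\mathsf T_WF$ for the family $x\mapsto W_x\star F$ over $U$. Put
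$$\operatorname{tr}(F)=R\Gamma_c\big(Y,(\operatorname{id},\operatorname{Fr})^*F\big).$$
By base change, $H^j\operatorname{tr}(W_z)=H^j_{\{0\},W}$, and similarly with several legs. In particular $\operatorname{tr}(\Delta)=C_c(Y(\mathbb F_q),E)$.

**2.2.2.** For $W\in\operatorname{Rep}\widehat G^d$ and $\mathcal L\in D(U^d)$, we have the integral Hecke functor $F\mapsto\operatorname{pr}_!(\mathsf T_WF\otimes\mathcal L)$. By fusion, these functors come from an action of a symmetric monoidal stable $\infty$-category. We denote its ind-completion by $\operatorname{Sat}$.

This is the category $\operatorname{Rep}(\widehat G)_{\operatorname{Ran}}$ of [AGKRRV1], in Verdier dual conventions. We use only its definition and its action, which do not require a proper curve. It acts on kernels on both sides. Compatibly with tensor products, we have
$$R\star\Delta\simeq\Delta\star R,\qquad \operatorname{tr}(F\star R)\simeq\operatorname{tr}(\operatorname{Fr}^*R\star F).\tag{2.1}$$
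Combining these isomorphisms gives the partial Frobenius morphisms.

We write $\int=\operatorname{pr}_![2](1)$ for homology along $U$. It is left adjoint to pullback.

### 2.3. The derived Satake category

**2.3.1.** The category $D^b_{G[[t]]}(\operatorname{Gr}_G)$ is monoidally equivalent to the category of perfect $\widehat G$-equivariant modules over $\operatorname{Sym}(V[-2])$. The Satake sheaf of $W$ corresponds to the free module on $W$, and Frobenius acts on $\operatorname{Ext}^2$ between Satake sheaves by $q$. See [BF, Theorem 5], and [BZSV, §§6.6–6.7] or [OA, §2] for positive characteristic.

Let $e:\mathbf 1\to V[2](1)$ be the tautological morphism. It is unique up to a scalar on each simple factor. Let $\Theta$ correspond to the augmentation module. The equivalence gives:

(a) every morphism $W\to W[2]$ factors through $e\star\operatorname{id}_W$;

(b) $\Theta\star e=0$ and $\Theta\star W\simeq W\star\Theta$;

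(c) ${}^pH^i(\Theta)=\Lambda^iV$.

The same holds with the order of convolution reversed.

**2.3.2.** On the affine curve $X\smallsetminus N$, the group $\operatorname{Ext}^2$ between two families of Satake sheaves equals the one in a fibre. Indeed, the fibrewise $\operatorname{Ext}^1$ vanishes and the curve has no $H^2$. So $e$ extends to a Frobenius invariant family $e_x$, and (a) holds in families.

The Satake sheaf of $V\boxtimes W$ over $U^2\ni(x,x')$ is a convolution in either order. We can therefore compare $e_x\star\operatorname{id}_{W_{x'}}$ and $\operatorname{id}_{W_{x'}}\star e_x$. They are canonically equal away from the diagonal. By local acyclicity, their difference with supports is the class of the diagonal times a $\widehat G$-morphism $\alpha_W:W\to V\otimes W$.

**Lemma 2.3.3.** *Suppose $g\geq1$. After rescaling $e$, we have $\alpha_W(w)=\sum t_a\otimes t^aw$, where $(t_a)$ and $(t^a)$ are dual bases of $V$.*

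**Proof.** The morphism $\alpha_W$ is natural in $W$. Moving $e_x$ across two legs and then fusing them gives $\alpha_{W\otimes W'}=\alpha_W\otimes1+1\otimes\alpha_{W'}$. So $\alpha$ is an invariant element of $V\otimes\operatorname{Lie}\widehat G$. It remains to see that it is nonzero on each simple factor.

Suppose that it vanishes on one factor. Take a nontrivial irreducible representation $W$ of the adjoint group of this factor, with highest weight $\lambda$. By 2.3.1(a), the Chern class of the determinant line bundle of the modification at $x$ acts on the sheaf of $W\boxtimes W$ in the same way for both orders of convolution.

Restrict to the section over $U^2$ given by the torus modification $\lambda x+\lambda x'$. Over it both convolution maps are isomorphisms, and the sheaf has rank one. The two line bundles differ by a nonzero multiple of the diagonal. The class of the diagonal in $H^2(U^2)$ is nonzero for $g\ge1$, a contradiction. $\square$

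## 3. Proof of Theorem 2

### 3.1. Reduction to a quasi-compact part

**Proposition 3.1.1.** *There are a quasi-compact open $Y_0\subset Y$ and a constant $c$ with the following property. Let $F$ be an ind-constructible complex on $Y\times T$. Suppose that $(W_{x_0}\star F)|_{Y_0\times T}$ lies in ordinary degrees $\ge m$ for all $W\in\operatorname{Rep}\bar G$. Then the stalk of $F$ at any $(\mathcal E,t)$ lies in degrees $\ge m+a(\mathcal E)-c$.*

**Proof of Theorem 2 admitting Proposition 3.1.1.** The morphism from a bounded Hecke stack at $x_0$ to $Y\times Y$ is affine. Indeed, since $G$ is closed in a matrix algebra, isomorphisms with bounded pole are cut out by closed conditions in a linear scheme of homomorphisms. By Artin vanishing, the kernels $W_{x_0}$ lie in degrees $\ge m$, with $m$ independent of $W$.

Apply the proposition in both variables. The stalk of $W_{x_0}$ at $(\mathcal E,\operatorname{Fr}\mathcal E)$ then lies in degrees $\ge m+2a(\mathcal E)-2c$. On a stratum whose automorphism groups are unipotent of dimension $a$, the functor $R\Gamma_c$ lowers degrees by at most $2a$. So $\operatorname{tr}(W_{x_0})$ lies in degrees $\geq m-2c$. The case of several legs follows from 2.1.1(a) and fusion. $\square$

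### 3.2. Galleries

Let $p:\widetilde Y\to Y$ be the stack with an additional Iwahori structure at $x_0$. For each simple affine reflection $s$, it is a $\mathbb P^1$-bundle over a stack of parahoric bundles. We call the fibres $s$-lines.

**Lemma 3.2.1.** *There is a quasi-compact open $\widetilde Y_0\subset\widetilde Y$ with the following property. Every geometric point $\mathcal E_0$ starts a sequence $\mathcal E_0,\dots,\mathcal E_r$, with $\mathcal E_r\in\widetilde Y_0$, such that for some reduced word $s_1\cdots s_r$:*

(i) *on the $s_i$-line through $\mathcal E_{i-1}$, the complement of $\mathcal E_{i-1}$ maps to $\widetilde Y$ by the constant morphism with value $\mathcal E_i$;*

(ii) *$\mathcal E_{i-1}$ is the only point of this line fixed by the automorphisms of the parahoric bundle, and $\operatorname{Aut}\mathcal E_i$ has codimension one in $\operatorname{Aut}\mathcal E_{i-1}$.*

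**Proof.** By [Ha], every $G$-bundle has a Borel reduction in which the degrees of the simple root bundles are bounded below by a fixed constant. Outside a quasi-compact open $\widetilde Y_0$, one of these degrees is therefore very large.

Let $\mathcal E_0\notin\widetilde Y_0$, and let $\mathcal U$ be the twisted unipotent radical of the corresponding maximal parabolic. It is filtered by line bundles of very large degree. Hence restriction from the global sections of $\mathcal U$ to its sections over $N+2x_0$ is surjective, and has a section as a morphism of varieties.

Over the formal disc at $x_0$, choose a maximal torus contained in the parabolic and in the Iwahori subgroup. The gradients of the simple affine roots span positively. So one of them, belonging to a reflection $s_1$, is a root of $\mathcal U$. Its affine root group acts simply transitively on the complement of $\mathcal E_0$ in the $s_1$-line. By the preceding paragraph, this action is realized by a family of automorphisms of $\mathcal E_0$. This proves (i).

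The automorphism group of the parahoric bundle is unipotent. Its image in $PGL_2$ is therefore exactly this root group, which proves (ii). Since $a$ decreases, repeating the construction leads to $\widetilde Y_0$.

Finally, the orbit of $\mathcal E_r$ under $\operatorname{Aut}\mathcal E_0$ in the affine flag variety has dimension $r$. It lies in a Schubert cell indexed by a subword of $s_1\cdots s_r$. So this word is reduced. $\square$

**Proof of Proposition 3.1.1.** Let $j_{w!}$ and $j_{w*}$ be the standard and costandard objects of the affine Hecke category. By (i), we have $(j_{s_i!}\star F')_{\mathcal E_{i-1}}=F'_{\mathcal E_i}[-1]$ for every $F'$. Since $j_{s*}$ is inverse to $j_{s!}$, for $\mathcal E_0$ above $\mathcal E$ we get
$$F_{\mathcal E}=(j_{w*}\star p^*F)_{\mathcal E_r}[-r],\qquad w=s_r\cdots s_1.\tag{3.1}$$
Here $a(\mathcal E)-r$ is bounded.

A bounded number of multiplications by simple reflections turns $w$ into a dominant translation $\lambda$. Thus $j_{w*}=b_1\star J_\lambda\star b_2$, where $J_\lambda$ is a Wakimoto sheaf and $b_1,b_2$ belong to a fixed finite set of complexes. By [AB], a triangulated functor from equivariant coherent complexes on the flag variety of $\bar G$ sends $W\otimes\mathcal O(\lambda)$ to $Z(W)\star J_\lambda$. The sheaf $Z(W)$ is central, and $Z(W)\star p^*F=p^*(W_{x_0}\star F)$ [Ga1].

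Resolve the diagonal of the flag variety by equivariant bundles $W_i\otimes\mathcal O(\mu_i)\boxtimes\mathcal O(\mu_i)$. Its structure sheaf is a direct summand of a sufficiently long finite part of this resolution. Therefore $\mathcal O(\lambda)$ is a summand of an iterated extension of objects $W\otimes\mathcal O(\mu)[k]$, with $\mu$ and $k$ in finite sets independent of $\lambda$.

By (3.1), $F_{\mathcal E}[r]$ is then a summand of an iterated extension of the complexes
$$\big(b_1\star J_\mu\star b_2\star p^*(W_{x_0}\star F)\big)_{\mathcal E_r}[k].$$
The finitely many functors $b_1\star J_\mu\star b_2$ have bounded amplitude. Their values on $\widetilde Y_0$ depend only on a fixed quasi-compact open. The proposition follows. $\square$

**Corollary 3.2.2.** *The kernel $\Delta$ belongs to $D(Y\times Y)$. There is a constant $c'$ such that $\operatorname{tr}(F)$ lies in degrees $\le c'$ for every perverse kernel $F$.*

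**Proof.** By (ii), $\mathcal E_0$ is defined over any algebraically closed field of definition of $\mathcal E_r$. Such a field can be chosen of transcendence degree at most a constant $d$. So the locus $Y_a$ where $a(\mathcal E)=a$ has dimension $\le d-a$.

On the image of $Y_a$ in $Y\times Y$, which has dimension $\le d-2a$, the stalks of $\Delta$ lie in degrees $\le2a$. Thus $\Delta\in{}^pD^{\le d}$. The diagonal is affine, which gives a lower bound.

The stalks of a perverse kernel along the graph of Frobenius over $Y_a$ lie in degrees $\le2a$. So we may take $c'=2a+2(d-a)=2d$. $\square$

## 4. Tempered kernels

### 4.1. Exactness of Hecke functors

Here $T$ is a product of copies of $Y$ and $U$.

**Proposition 4.1.1.** *Let $F\in D(Y\times T)$.*

(i) *The condition $\Theta_z\star F=0$ does not depend on $z\in X\smallsetminus N$. It holds if and only if it holds for all simple constituents of $F$. We then call $F$ anti-tempered.*

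(ii) *If $F$ is perverse and $x:T\to X\smallsetminus N$ is a projection or a constant, then ${}^pH^i(W_x\star F)$ is anti-tempered for $i\ne0$.*

We need three lemmas. We say that $e_x$ *splits on* $F$ if $F\to V_x\star F[2]$ is a split monomorphism.

**Lemma 4.1.2.** *Let $F$ be simple and $i\neq 0$. Then $e_x$ splits on every simple constituent $Q$ of ${}^pH^i(W_x\star F)$.*

**Proof.** The complex $W_x\star F$ is a projective direct image of a pure perverse sheaf. Let $\eta$ be the class of the relatively ample determinant bundle. By the decomposition and hard Lefschetz theorems [BBDG, Su], the identity of $Q[|i|]$ factors through
$$\eta^{|i|}:W_x\star F\to W_x\star F[2|i|].$$
By 2.3.1(a), $\eta$ factors through $e_x$. We conclude by naturality of $e_x$. $\square$

**Lemma 4.1.3.** *Fix $z$. A simple $F$ is killed by $\Theta_z$ if and only if $e_z$ splits on it. A complex is killed by $\Theta_z$ if and only if its simple constituents are.*

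**Proof.** If $e_z$ splits on a complex, then $\Theta_z$ kills it, by 2.3.1(b). If $\Theta_z$ kills a simple $F$, then 2.3.1(c) shows that $F$ occurs in ${}^pH^{-1-i}((\Lambda^iV)_z\star F)$ for some $i\geq1$. So Lemma 4.1.2 applies.

The Serre subcategory whose constituents are these simple objects is stable under all $W_z$, by 2.3.1(b). Modulo this subcategory, the $W_z$ are t-exact by Lemma 4.1.2. Hence in the quotient $\Theta_z\star F$ and $F$ have the same lowest cohomology. This proves one direction of the last assertion, and the other is dévissage. $\square$

**Lemma 4.1.4.** *Let $z,z'$ be rational points of $X\smallsetminus N$. Let $F$ be a locally constructible Weil complex on $Y$ on which $e_z$ splits geometrically. Then its trace function $f$ is killed by the Hecke operator $h$ at $z'$ with Satake transform $\det(1-q^{-1}\operatorname{Ad})$.*

**Proof.** The family $e$ gives a morphism of ind-lisse Weil sheaves from the constant sheaf $C_c(Y(\mathbb F_q),E)$ to $H^2_{\{0\},V}(1)$. It commutes with $h$ away from $z'$, hence everywhere. Frobenius at $z'$ acts by $q$ on its image in $H^2_{\{0\},V}$. By Cayley–Hamilton, $e\circ h=0$ at $z'$, hence also at $z$.

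Now consider coevaluation followed by evaluation:
$$C_c(Y(\mathbb F_q),E)=\operatorname{tr}(\Delta)\longrightarrow\operatorname{tr}(\mathbb DF\boxtimes F)\longrightarrow E.$$
This is the pairing with $f$, because true and naive local terms agree for Frobenius [GV]. The first arrow commutes with $e_z$ acting in the second variable, and $e_z$ is injective on the cohomology of the middle term. So the pairing with $f$ kills $\ker e_z$, which contains the image of $h$. Since $V$ is self-dual, $h$ is its own transpose. $\square$

**Proof of Proposition 4.1.1.** (i) By Lemma 4.1.3, it is enough to take $F$ simple with $e_z$ split, and to show that $e_{z'}$ splits. Enlarge $\mathbb F_q$ so that $z,z'$ are rational and $F$ is pure of weight zero. Apply Lemma 4.1.4 to the fibres of $F$ over all points of $T$, over all finite extensions. Trace functions determine classes in the Grothendieck group, so locally
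$$\sum_{i=0}^n(-1)^i\big[(\Lambda^iV)_{z'}\star F(i)\big]=0.$$
The $i$-th term is pure of weight $-2i$. Thus $F$ occurs in ${}^pH^{2i}((\Lambda^iV)_{z'}\star F)$ for some $i>0$. Apply Lemma 4.1.2.

(ii) We may assume $F$ simple. By Lemma 4.1.2, a constituent $Q$ in nonzero degree has $e_z$ split on each fibre $x=z$. By (i), $\Theta_y$ kills each of these fibres. So it kills $Q$. $\square$

### 4.2. The quotient category

**4.2.1.** From now on $\Theta$ means $\Theta_y$. Let $\mathcal D^c(T)$ be the quotient of $D(Y\times Y\times T)$ by the objects with $\Theta\star F\star\Theta=0$. The argument of Lemma 4.1.3 shows that these are the complexes each of whose constituents is anti-tempered in at least one of the two variables.

So the quotient has a bounded t-structure, whose heart $\mathcal P(T)$ is the Serre quotient. For $T=U^d$ we shift it so that pullback from a point is t-exact. Put $\mathcal D(T)=\operatorname{Ind}\mathcal D^c(T)$, with cohomology functors $h^i$. We omit $T$ when it is a point.

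The operations along $U$ and the two actions of $\operatorname{Sat}$ commute with $\Theta$, so they descend to these categories. By Proposition 4.1.1, the left and right Hecke functors are t-exact. The functor $\int$ and restriction to a point of $U$ are right t-exact.

**4.2.2.** Let $\mathfrak s$ be the image of $E[\pi]$ in the endomorphisms of the fibre of a local system belonging to $D(U)$. An $\mathfrak s$-module $F$ in $\operatorname{Ind}\mathcal P$ defines a locally constant family $F^\natural\in\operatorname{Ind}\mathcal P(U)$.

The functor $F\mapsto F^\natural$ is exact and fully faithful, and its image is stable under subquotients. For perverse sheaves this follows from the Künneth formula and the simplicity of exterior products of simple objects. It passes to Serre quotients and to ind-objects.

Since $U$ is a connected affine curve, the homology of the pair $(U,x_0)$ with coefficients in a local system is concentrated in degree one. Hence
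$$\operatorname{fib}\Big(F\to\int F^\natural\Big)=H_1(U,x_0;\mathfrak s)\otimes_{\mathfrak s}F,\tag{4.1}$$
where $H_1(U,x_0;\mathfrak s)$ is a projective $\mathfrak s$-module of finite type.

We call $F\in\operatorname{Ind}\mathcal P$ *$\mathfrak s$-lisse* if $\mathsf T_VF$ has the form $F'^\natural$ for an $\mathfrak s$-module $F'$.

**Lemma 4.2.3.** *An $\mathfrak s$-lisse object $F$ is a filtered colimit of $\mathfrak s$-lisse objects of $\mathcal P$.*

**Proof.** Let $F_1\to F$ be a morphism with $F_1\in\mathcal P$. Then $\mathsf T_VF_1\to\mathsf T_VF$ factors through $F_2^\natural$, for an $\mathfrak s$-module $F_2\in\mathcal P$. Let $Q$ be the kernel of $\mathsf T_VF_1\to F_2^\natural$.

The functor $\mathsf T_V:\mathcal P\to\mathcal P(U)$ has the left adjoint $Q\mapsto h^0\int V_x\star Q$. Let $F_3$ be the cokernel of the adjoint morphism $h^0\int V_x\star Q\to F_1$. Then $F_1\to F$ factors through $F_3$. Moreover $\mathsf T_VF_3$ is a quotient of $\mathsf T_VF_1/Q\subset F_2^\natural$. So $F_3$ is $\mathfrak s$-lisse. $\square$

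**4.2.4.** For a quasi-compact open $\Omega\subset Y\times Y$, let $\mathcal P_\Omega$ be the quotient of $\mathcal P$ by the perverse sheaves vanishing on $\Omega$. Its objects have finite length.

We call $F\in\mathcal D$ *locally finite* if it is bounded above and every $h^iF$ has finite length in every $\operatorname{Ind}\mathcal P_\Omega$. This property is preserved by cones, by subquotients in the heart, and by Hecke functors at a fixed point.

**Lemma 4.2.5.** *Let $k\geq1$, and let $F\in\mathcal D$ be bounded above. Then $F$ is locally finite if and only if each cohomology sheaf of $\Theta^{\star k}\star F\star\Theta^{\star k}$ is constructible on every $\Omega$.*

**Proof.** The functor $F\mapsto(\Theta^{\star k}\star F\star\Theta^{\star k})|_\Omega$ has bounded amplitude. It kills the perverse sheaves which vanish on a sufficiently large $\Omega'$. This gives one implication.

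For the other, note that the top cohomology of $\Theta^{\star k}$ is the unit. So in $\mathcal D$ there is a morphism
$$h^{i+2kn}(\Theta^{\star k}\star F\star\Theta^{\star k})\to h^iF.$$
Its cokernel is a finite extension of subquotients of Hecke transforms of the $h^{i'}F$ with $i'>i$. Use descending induction on $i$. $\square$

## 5. Finiteness of Hecke eigenkernels

From now on $g\geq2$. Fix a continuous semisimple $\sigma:\pi\to\bar G(E)$ which extends to $\Gamma$. Let $S\subset\bar G$ be its centralizer, a reductive group.

The Zariski closure of $\sigma(\pi)$ has semisimple identity component [De, 1.3.9], hence a finite outer automorphism group. So, over a finite extension of $\mathbb F_q$, we can extend $\sigma$ to the Weil group with values in this closure. Frobenius then commutes with $S$, and the local system $V_\sigma$ is pure of weight zero [LL]. In this section, weights refer to this structure.

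### 5.1. Construction and statement

**5.1.1.** Let $B$ be a commutative $E$-algebra. Let $\rho:\pi\to\bar G(B)$ be continuous, with image spanning a finite dimensional subalgebra $\mathfrak s$ of $\operatorname{End}V\otimes B$. Assume that the simple $\mathfrak s$-modules occur in $V_\sigma$. Let $L=V\otimes B$ be the resulting ind-local system.

Consider the commutative algebra $\mathcal O=\mathcal O(\bar G)_{x_0}\otimes B$ in $\operatorname{Sat}$. Over it, $V_{x_0}$ is identified with the vector space $V$. We call this identification the *framing*. Define two $\mathcal O$-modules:
$$\mathbf f=\mathcal O\otimes_B(V_{x_0}\otimes L_{x_0}),\qquad \mathbf b=\mathcal O\otimes_B\int(V\otimes L).$$
The point $x_0$ gives a morphism $\mathbf f\to\mathbf b$, whose fibre we denote by $P$. The framing and the Killing form give $\mathbf f\to\mathcal O$. Put
$$\beta=\mathbf b\sqcup_{\mathbf f}\mathcal O=\operatorname{cone}(P\to\mathcal O),\qquad R_\rho=\varinjlim_d\operatorname{Sym}^d_{\mathcal O}\beta,\qquad K_\rho=R_\rho\star\Delta.$$

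Thus $R_\rho$ is the Koszul algebra of $P\to\mathcal O$. It has a filtration with graded pieces $\Lambda^dP[d]$, it commutes with base change in $B$, and it acts by right t-exact functors. By (2.1), $K_\rho$ is an $R_\rho$-bimodule. If $S$ acts on $B$ and $\rho$ is equivariant, then $S$ acts on $R_\rho$ through $B$ and by changing the framing.

**Theorem 5.1.2.** *The object $K_\sigma\in\mathcal D$ is locally finite.*

We first justify the name eigenkernel.

**Lemma 5.1.3.** *Let $F\in\operatorname{Ind}\mathcal P$ be an $R_\rho$-module. The action of $\mathbf b$ induces an isomorphism $\varphi:\mathsf T_VF\to F\otimes_BL$. Its tensor powers commute with all $\bar G$-morphisms between tensor powers of $V$.*

**Proof.** Adjunction gives $\varphi$, and transposition gives $\psi:F\otimes_BL\to\mathsf T_VF$. At $x_0$ they are the framing and its inverse. By 4.2.2, $\varphi\psi$ is the identity. So $Q=\ker\varphi$ is a direct summand with zero fibre at $x_0$.

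The inclusion of $Q$ is adjoint to a morphism $V_x\star Q\to F\boxtimes E$. By 4.2.2, its image has the form $F'\boxtimes E$. Restriction to $x_0$ is right exact, so $F'=0$, and hence $Q=0$.

The last assertion concerns morphisms between locally constant families. It can be checked at $x_0$, where it is a property of the framing. $\square$

### 5.2. Strategy of the proof of Theorem 5.1.2

Put $U^\circ=U\smallsetminus\{x_0\}$. A *rigidified deformation* of $\sigma$ is a deformation of the $\bar G$-local system, identified with the constant deformation at $x_0$ and on the punctured henselizations at the points of $X\smallsetminus U$. Such deformations have tangent space $H^1_c(U^\circ,V_\sigma)$ and obstruction space $H^2_c(U^\circ,V_\sigma)$.

**Lemma 5.2.1.** *After enlarging $\mathbb F_q$, there is a subspace $\Lambda\subset H^1_c(U^\circ,V_\sigma)$, stable under $S$ and Frobenius and pure of weight $1$, with the following properties. Put $\widetilde B=\operatorname{Sym}\Lambda^*$, and let $B$ be its quotient by the $S$-invariants of positive degree. Write $\mathfrak m$ for both augmentation ideals.*

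(i) *There are compatible rigidified deformations of $\sigma$ over the rings $\widetilde B/\mathfrak m^m$, equivariant for $S$ and Frobenius.*

(ii) *Their images over the rings $B/\mathfrak m^m$ come from one $\rho:\pi\to\bar G(B)$ as in 5.1.1.*

(iii) *The morphism $\bar G\times^S\operatorname{Spec}B\to\operatorname{Hom}(\pi,GL(V))$ is a closed immersion.*

(iv) *Every irreducible representation of $S$ occurs in $B$.*

**Proof.** Assume that $x_0$ is rational, and let $\jmath:U^\circ\to X$ be the inclusion. The space $H^1_c(U^\circ,V_\sigma)$ has weights $\le1$. Its weight one part is $H^1(X,\jmath_*V_\sigma)$, which carries a symplectic form $\omega$.

Write $V_\sigma=\bigoplus W\otimes L_W$ with $W\in\operatorname{Irr}S$, and put $r_W=\operatorname{rk}L_W=r_{W^*}$. By the Euler characteristic formula, the space $C_W=H^1(X,\jmath_*L_W)$ has dimension at least $(2g-2)r_W\ge2r_W$.

For each pair $W\not\simeq W^*$, choose a Frobenius stable subspace of dimension $r_W$ in $C_W$, and another in its annihilator in $C_{W^*}$. For $W\simeq W^*$, choose a stable isotropic subspace of dimension $r_W$ in $C_W$; this exists after squaring Frobenius. We obtain an isotropic $\Lambda\simeq V|_S$.

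(i) The inclusion of $\Lambda$ gives the deformation modulo $\mathfrak m^2$. For $m\geq2$, the obstruction to lifting from $\mathfrak m^m$ to $\mathfrak m^{m+1}$ is a Frobenius invariant element of $H^2_c\otimes\operatorname{Sym}^m\Lambda^*$. This space has weight $2-m$, so only $m=2$ matters.

For $m=2$ the obstruction is $\xi\mapsto\frac12[\xi\cup\xi]$. The space $H^2_c$ is dual to $\operatorname{Lie}S$, and for $s\in\operatorname{Lie}S$ we have
$$\langle[\xi\cup\xi],s\rangle=\pm\,\omega(s\xi,\xi)=0.$$
So lifts exist. They form a torsor under $H^1_c\otimes\operatorname{Sym}^m\Lambda^*$, which has negative weights. Exactly one lift is therefore fixed by Frobenius. By uniqueness it is fixed by $S$.

(ii) By equivariance, the images of the elements of $\pi$ lie in $\varprojlim(\operatorname{End}V\otimes B/\mathfrak m^m)^S$. Modules of covariants are of finite type over the invariants, and $B^S=E$. So this limit is the finite dimensional algebra $(\operatorname{End}V\otimes B)^S$.

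(iii) The span $\mathfrak s$ of $\rho(\pi)$ is stable under Frobenius, hence is a graded subspace. Consider the matrix coefficients of $hsh^{-1}$, for $s\in\mathfrak s$ and $h\in\bar G$ variable. In degree zero they generate $\mathcal O(\bar G/S)$, because the orbit of $\sigma$ is closed. In degree one they span the fibres of $\bar G\times^S\Lambda^*$, because $\Lambda$ injects into $H^1(U,V_\sigma)$. So they generate $(\mathcal O(\bar G)\otimes B)^S$.

(iv) Every irreducible representation of $S$ occurs in one of $\bar G$, hence in $\operatorname{Sym}V\simeq\widetilde B$ by Kostant's theorem. An equivariant graded lift of $B$ generates $\widetilde B$ over the invariants. $\square$

Theorem 5.1.2 will follow from the next two propositions.

**Proposition 5.2.2.** *Let $\rho$ be a rigidified deformation of $\sigma$ over an Artinian local ring $B$. Let $\rho_\xi$ be its deformation over $B[\epsilon]$ given by $\xi\in H^1_c(U^\circ,L)$. Then the connecting morphism $\partial$ of the triangle $K_\rho\to K_{\rho_\xi}\to K_\rho$ is zero on all the $h^i$.*

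**Proposition 5.2.3.** *For $\rho$ as in Lemma 5.2.1, the invariant part $(K_\rho)^S$ is locally finite.*

**Proof of Theorem 5.1.2 admitting these propositions.** Write $K(B')$ for the eigenkernel over a ring $B'$ appearing in Lemma 5.2.1.

**Step 1.** We show by induction on $m$ that the connecting morphisms
$$o_m:h^iK(\widetilde B/\mathfrak m^m)\to h^{i+1}K_\sigma\otimes\operatorname{Sym}^m\Lambda^*$$
vanish. For $v\in\Lambda$, consider the homomorphism
$$\widetilde B/\mathfrak m^{m+1}\to(\widetilde B/\mathfrak m^m)[\epsilon],\qquad f\mapsto f+\epsilon\,\partial_vf.$$
It defines a deformation as in Proposition 5.2.2. The connecting morphism of this deformation is $\partial_v\circ o_m$, followed by
$$h^{i+1}K_\sigma\otimes\operatorname{Sym}^{m-1}\Lambda^*\to h^{i+1}K(\widetilde B/\mathfrak m^m).$$
The last arrow is injective by induction. So $\partial_v\circ o_m=0$ for all $v$, and therefore $o_m=0$.

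Since $\widetilde B\to B$ is surjective in each degree, the connecting morphisms for $B$ also vanish, again by induction. Thus $h^iK(B/\mathfrak m^m)$ has a filtration with graded pieces $h^iK_\sigma\otimes B_d$, for $0\leq d<m$.

**Step 2.** Fix $\Omega$. For an ind-mixed perverse kernel, let $\lambda_w$ be the length in $\operatorname{Ind}\mathcal P_\Omega$ of its graded piece of weight $w$. Put $\lambda=\sum_w\lambda_w$.

The fibre of $K(B)\to K(B/\mathfrak m^m)$ is $K(B)\otimes_B\mathfrak m^m$. It is a colimit of mixed complexes of weights $\le n^2-m$. Indeed, $\Delta$ has weights $\leq0$, and $\mathcal O$ and $\mathbf b$ do not raise weights. The remaining factors $\Lambda^k\mathbf f[k]$ in $\operatorname{Sym}^d\beta$ vanish for $k>n^2$.

Hence, for fixed $i,w$ and large $m$,
$$\lambda_w\big(h^iK(B)^S\big)=\lambda_w\big(h^iK(B/\mathfrak m^m)^S\big)=\sum_{d<m}\lambda_w\big((h^iK_\sigma\otimes B_d)^S\big).$$
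Let $m\to\infty$ and sum over $w$. By Proposition 5.2.3, $\lambda((h^iK_\sigma\otimes B)^S)$ is finite. By Lemma 5.2.1(iv), only finitely many isotypic components of $h^iK_\sigma$ are nonzero in $\operatorname{Ind}\mathcal P_\Omega$, and each has finite length. $\square$

### 5.3. Proof of Proposition 5.2.2

Write $K=K_\rho$ and $R=R_\rho$. We express $\partial$, on cohomology, as a difference of two natural transformations.

**Step 1.** For a $B$-module $F$ in $\mathcal D$, consider the composition
$$F\xrightarrow{\ \xi\ }R\Gamma_c(U^\circ,F\otimes_BL)[1]\xrightarrow{\ e\ }R\Gamma_c(U^\circ,\mathsf T_VF\otimes_BL)[3]\longrightarrow\int(\mathsf T_VF\otimes_BL)[1].$$
It is natural in $F$. For $F\in\mathcal D^{\le i}$ its target lies in $\mathcal D^{\le i-1}$. Applying naturality to $\tau^{\le i}F\to F$, we see that it is always zero on $h^i$.

Take $F=K$ and compose with the action of $R$. We get $\theta:K\to K[1]$. The same construction on the right gives $\theta':K\to K[1]$. Both are zero on cohomology. So it is enough to show that $\partial=\pm(\theta-\theta')$ on cohomology.

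**Step 2.** The multiplication maps $\mu_d:\beta^{\otimes d}\star\Delta\to K$ are jointly surjective on cohomology, since $\operatorname{Sym}^d\beta$ is a summand of $\beta^{\otimes d}$. Here tensor products are over $\mathcal O$. Let $\nu_k:\beta^{\otimes d}\star\Delta\to\beta\star K$ multiply all factors except the $k$-th.

In $\theta\mu_d$, the morphism $e_x$ is inserted to the left of the $d$ factors. In $\theta'\mu_d$ it is inserted to their right. We move it across one factor at a time.

Since $x\in U^\circ$, the morphism $e_x$ commutes canonically with $\mathcal O$ and $\mathbf f$. Its commutator with $\beta$ therefore factors through $\beta\to\mathbf b/\mathbf f=P[1]$. By Lemma 2.3.3, the commutator is the class of the diagonal times $\alpha_V$. Integrating over $x$ against $\xi$ turns the class of the diagonal into cap product with $\xi$. So crossing one factor contributes
$$\kappa:\ \beta\longrightarrow P[1]\xrightarrow{\ \cap\,\xi\ }\mathcal O\otimes_B\int(V\otimes L\otimes_BL)[1]\xrightarrow{\ \kappa_0\ }R[1].$$
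Here $\kappa_0$ applies $\alpha_V$, includes the diagonal in $U^2$ and multiplies in $R$. In symbols,
$$\kappa_0(v\otimes l\otimes l')=\sum_a(t_a\otimes l')\cdot([t^a,v]\otimes l).$$
Denote also by $\kappa$ the induced morphism $\beta\star K\to K[1]$. We have obtained
$$(\theta-\theta')\mu_d=\sum_k\kappa\,\nu_k.\tag{5.1}$$

**Step 3.** The local system of $\rho_\xi$ is the extension of $L$ by $L$ with class $\operatorname{ad}\xi$, split at $x_0$. So the connecting morphism for $\beta$ factors through the same cap product. Composed with $\beta\to R$, it is the morphism $\kappa'$ defined like $\kappa$, with $\kappa_0$ replaced by
$$\kappa'_0(v\otimes l\otimes l')=v\otimes[l',l].$$
The Leibniz rule for tensor powers gives
$$\partial\mu_d=\sum_k\kappa'\nu_k.\tag{5.2}$$

**Step 4.** Put $F=h^{i+1}K$. By Lemma 5.1.3 and (4.1), we have $h^i(P\star K[1])=P\star F$. By naturality for truncations, both $h^i\kappa$ and $h^i\kappa'$ factor through the same morphism
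$$h^i(\beta\star K)\to P\star F\to h^0\int(\mathsf T_VF\otimes_BL\otimes_BL).$$
The remaining arrows to $F$ are induced by $\kappa_0$ and $\kappa_0'$. Under $\varphi$, which respects the bracket, they come from the pairings
$$\langle[l',v],l\rangle\qquad\text{and}\qquad\langle v,[l',l]\rangle.$$
These are opposite, by invariance of the Killing form. Comparing (5.1) and (5.2) finishes the proof. $\square$

### 5.4. Proof of Proposition 5.2.3

Write $R^S=(R_\rho)^S$ and $K^S=R^S\star\Delta$. Let $\mathfrak s$ be as in 5.1.1.

**Step 1.** *If $F\in\mathcal P$ is $\mathfrak s$-lisse, then every $h^i(R^S\star F)$ belongs to $\mathcal P$.*

Let $C$ be the ring of functions on the scheme of algebra homomorphisms $\mathfrak s\to\operatorname{End}V$. It is of finite type. Put $\widetilde F=\mathcal O(\bar G)_{x_0}\star F$. By the framing, $\mathfrak s$ acts on $V\otimes\widetilde F$. The matrix coefficients commute with each other, as one sees on $\mathsf T_V\mathsf T_V\widetilde F$. So $\widetilde F$ is a $\bar G$-equivariant $C$-module.

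By (4.1), $R_\rho\star F$ is computed by $\operatorname{Kos}\otimes_C\widetilde F$, where $\operatorname{Kos}$ is the Koszul complex of
$$H_1(U,x_0;V_C\otimes L)\longrightarrow C\otimes B.$$
The source is projective of finite type. The image is the ideal expressing that the Killing pairing of $V_C$ with $L$ is $\pi$-invariant, that is, that the two representations of $\pi$ on $V$ coincide.

Put $\operatorname{Kos}'=\operatorname{Ind}_S^{\bar G}\operatorname{Kos}$. By Lemma 5.2.1(iii), $H^0(\operatorname{Kos}')$ is a quotient of $C$. The other cohomology modules are of finite type over it. The terms of $\operatorname{Kos}'$ are projective equivariant $C$-modules. Hence $\operatorname{Kos}'$ is homotopy equivalent to a bounded above complex with terms $C\otimes W_k$, where $\dim W_k<\infty$.

So $R^S\star F=(\operatorname{Kos}'\otimes_C\widetilde F)^{\bar G}$ is computed by a complex with terms $(W_k)_{x_0}\star F\in\mathcal P$.

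**Step 2.** Fix $i$. By Lemmas 5.1.3 and 4.2.3, the object $\tau^{\ge i}K^S$ lies in the subcategory generated under colimits and shifts by the $\mathfrak s$-lisse objects of $\mathcal P$. These objects are compact in $\mathcal D$, and so is $\Delta$, by Corollary 3.2.2. Therefore the unit $\Delta\to\tau^{\ge i}K^S$ factors through a finite extension $F$ of shifts of them.

Applying $R^S$ and then its action gives
$$K^S=R^S\star\Delta\longrightarrow R^S\star F\longrightarrow R^S\star\tau^{\ge i}K^S\longrightarrow\tau^{\ge i}K^S.$$
The composition is the truncation morphism. So $h^iK^S$ is a direct summand of $h^i(R^S\star F)$, which belongs to $\mathcal P$ by Step 1. $\square$

## 6. Proof of Theorem 1

We return to the original field $\mathbb F_q$. Write $R=R_\sigma$, $R'=\operatorname{Fr}^*R$, $K=K_\sigma$ and $L=V_\sigma$.

### 6.1. The trace of Frobenius on bimodules

**6.1.1.** For $F\in\mathcal D$, put $\operatorname{Tr}(F)=\operatorname{tr}(\Theta\star F\star\Theta)$. This functor satisfies (2.1), since the legs avoid the orbit of $y$. By Corollary 3.2.2, it is right t-exact up to a fixed shift.

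For $x\in U$ we have a tautological morphism $V_x\to R\otimes L_x$, and similarly for $R'$. Coevaluation then gives
$$t_x:\mathbf 1\to V_x\otimes V_x\to R\otimes R'\otimes L_x\otimes L_{\operatorname{Fr}x}.$$
Let $\mathscr F$ be the subalgebra of the commutative ring $\operatorname{Hom}_{\operatorname{Sat}}(\mathbf 1,R\otimes R')$ generated by the coefficients of $t_x$. It is of finite type. It does not depend on $x$, because the $t_x$ form a horizontal section.

If $F$ is an $R$-bimodule, then $\mathscr F$ acts on $H^*\operatorname{Tr}(F)$ by
$$\operatorname{Tr}(F)\to\operatorname{Tr}(R'\star R\star F)\simeq\operatorname{Tr}(R\star F\star R)\to\operatorname{Tr}(F).$$

**Proposition 6.1.2.** *If $F$ is a locally finite $R$-bimodule, then each $H^j\operatorname{Tr}(F)$ is of finite type over $\mathscr F$.*

**Proof. Step 1.** Let $Q\in D(Y\times Y)$ be extended by zero from a quasi-compact open, and let $F=R\star Q\star R$. We show that $F$ is locally finite and satisfies the conclusion.

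By Theorem 5.1.2 and Lemma 4.2.5, the kernel $\Theta\star K\star\Theta$ is bounded above and has locally constructible cohomology sheaves. So does
$$\Theta^{\star2}\star F\star\Theta^{\star2}=(\Theta\star K\star\Theta)\star Q\star(\Theta\star K\star\Theta),$$
since these convolutions are taken over quasi-compact stacks. By Lemma 4.2.5, $F$ is locally finite. In the same way, $R\star Q$ is locally finite.

We have $\operatorname{Tr}(F)=\operatorname{Tr}(R'\star R\star Q)$. The last kernel has quasi-compact support in the second variable. For it we may replace $\operatorname{Tr}$ by the functor $\operatorname{Tr}_1$ which integrates only over a large quasi-compact open of $Y$. This functor sends locally finite objects to bounded above complexes with finite dimensional cohomology groups.

By dévissage, it is enough to treat $\operatorname{Tr}_1(R'\star F')$ for the $R$-modules $F'=h^i(R\star Q)$. Let $x_0'$ be the base point of $R'$. Lemma 5.1.3 identifies $\mathcal O(\bar G)_{x_0'}\star F'$ with $\mathcal O(\bar G)\otimes F'$. By (4.1), $R'\star F'$ is then the tensor product of $F'$ with a bounded complex of projective $\mathcal O(\bar G)$-modules of finite type. The coefficients of $t_{x_0'}$ act as the matrix coefficients of $V$, which generate $\mathcal O(\bar G)$. This proves the claim.

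**Step 2.** Let $F$ be a bimodule in the heart whose image in $\operatorname{Ind}\mathcal P_\Omega$ is zero, for a fixed sufficiently large $\Omega$. Then $\Theta\star F\star\Theta$ vanishes on $Y_0\times Y_0$. By the framings, its left and right Hecke transforms at $x_0$ by representations of $\bar G$ are direct sums of copies of itself. Apply Proposition 3.1.1 in both variables with $m$ arbitrarily large. All stalks vanish, so $\operatorname{Tr}(F)=0$.

**Step 3.** We prove the proposition for all locally finite bimodules in $\mathcal D^{\le0}$ at once, by descending induction on $j$. For large $j$ the groups vanish.

By the induction hypothesis, we may assume that $F$ lies in the heart. Choose a perverse kernel $F_1$ and a morphism $F_1\to F$ which is surjective in $\operatorname{Ind}\mathcal P_\Omega$. Let $f$ be a smooth morphism from an affine scheme onto $\Omega$, viewed as a morphism to $Y\times Y$. Put $Q=f_!f^!F_1$. It is bounded and lies in perverse degrees $\leq0$. We obtain a triangle of locally finite bimodules
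$$F''\longrightarrow R\star Q\star R\longrightarrow F.$$
Here $F''\in\mathcal D^{\le1}$, and Step 2 applies to $h^1F''$. So there is an exact sequence
$$H^j\operatorname{Tr}(R\star Q\star R)\to H^j\operatorname{Tr}(F)\to H^{j+1}\operatorname{Tr}(\tau^{\le0}F'').$$
Its outer terms are of finite type, by Step 1 and by induction. $\square$

### 6.2. A Nakayama lemma

Let $\mathscr I\subset\mathscr A$ be the ideal expressing that the restriction of a parameter to $\pi$, projected to $\bar G$, equals $\sigma$.

**Lemma 6.2.1.** *Let $Q$ be a nonzero equivariant $\mathscr A$-module which is a finite extension of subquotients of modules $M^j_\sigma\otimes W'$. Then $Q\ne\mathscr IQ$.*

**Proof.** We may replace $Q$ by any nonzero equivariant quotient. So we assume that it is a subquotient of one $M^j_\sigma\otimes W'$. Fix a place $u$ of $U$. By 2.1.1(b), we may also assume that $Q$ is killed by a maximal ideal $\mathfrak n$ of $\mathscr H_u$. Then the spaces $Q_W=(Q\otimes W)^{\widehat G}$, for $W\in\operatorname{Rep}\widehat G^I$, are finite dimensional continuous representations of $\Gamma^I$.

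Fix $E\simeq\mathbb C$. By [LL] and [De, 3.4.1], a finite dimensional continuous representation of $\Gamma$ has a functorial filtration by real weights, and $\pi$ acts semisimply on the graded pieces.

Take $W\in\operatorname{Rep}\widehat G$. Then $Q_W$ is a subquotient of $H^j_{\{0,1\},W\boxtimes W'}$. Let $\zeta$ be an eigenvalue of Frobenius at $u$ on $Q_W$. The pair $(\mathfrak n,\zeta)$ extends to a character of the commutative algebra of operators on this group generated by $\mathscr H_u$ and both partial Frobenius operators at $u$.

By 2.1.1(c), the value $\zeta'$ of the second operator lies in a finite set depending only on $\mathfrak n$ and $W'$. By 2.1.1(d), $\zeta\zeta'$ has integral weight $\le j$. So the weights of all the $Q_W$ lie in finitely many translates of $\mathbb Z_{\leq0}$. Let $w$ be the largest one.

For several legs, the weight filtration of the diagonal action is the convolution of the weight filtrations of the factors. It is therefore stable under $\Gamma^I$. So the parts of weight $<w$ form a submodule of $Q$, and we divide by it.

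Now $Q_{V\boxtimes W}$ is pure for the diagonal action. Its two weight filtrations are then opposite, so it is a direct sum of pieces pure for each factor. Hence $\pi$ acts semisimply on $V\otimes Q$, with constituents occurring in $V_\sigma$.

Thus $Q$ is an equivariant sheaf on a scheme of finite type of homomorphisms $\pi\to\bar G$, whose reduced subscheme is the orbit of $\sigma$. Since $Q\neq0$, its fibre at $\sigma$ is nonzero. $\square$

### 6.3. End of the proof

**6.3.1.** Put $\widetilde M^j=H^j\operatorname{Tr}(\mathcal O(\widehat G)_{x_0}\star\Delta)$. These groups vanish for large $j$.

The complex $\Theta\star\Theta$ has perverse cohomologies $W_0=\mathbf 1,W_1,\dots,W_{2n}$ in degrees $0,\dots,2n$. By 2.1.1(a), we get a finite spectral sequence
$$M^{j-i}\otimes W_i\ \Longrightarrow\ \widetilde M^j.\tag{6.1}$$
It also exists with additional legs moving in $U$, compatibly with their partial Frobenius morphisms. Ind-lisse sheaves on $U^I$ with monodromy through $\pi^I$ are stable under extensions, by the Künneth formula. So the construction of 2.1.1(c) makes $\widetilde M^j$ a continuous $\mathscr A$-module, and (6.1) is $\mathscr A$-linear.

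**Proposition 6.3.2.** *Each $\widetilde M^j_\sigma$ is of finite type over $\mathscr A$.*

**Proof.** Put $K'=\mathcal O(\widehat G)\otimes_{\mathcal O(\bar G)}K$. It is a direct summand of $W_{x_0}\star K$ for some $W$, hence a locally finite bimodule. The Koszul filtration of $R$ and (4.1) give a spectral sequence
$$H_k(\operatorname{Kos};\widetilde M^i)\ \Longrightarrow\ H^{i-k}\operatorname{Tr}(K').\tag{6.2}$$
Here $\operatorname{Kos}$ is the Koszul complex of 5.4 with $B=E$. It is defined on each submodule of finite type, hence on their union. Its homology is killed by $\mathscr I$, so only the $\sigma$-parts contribute, and $H_0=\widetilde M^i_\sigma/\mathscr I\widetilde M^i_\sigma$. The Koszul homology of a module of finite type is of finite type.

The operators coming from $\mathscr A$ are defined using an additional leg, so they act on the whole spectral sequence.

On its abutment, $\mathscr F$ acts through these operators. Indeed, $t_{x_0}$ creates two legs at $x_0$, absorbs one by the framing, applies partial Frobenius to the other, and absorbs it by the tautological morphism of 6.1.1. That morphism commutes with parallel transport. So the coefficients of $t_{x_0}$ act as the matrix coefficients in $V$ of an element of $\Gamma$ of degree $\pm1$.

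We argue by descending induction on $j$. Consider the edge morphism
$$\widetilde M^j_\sigma/\mathscr I\widetilde M^j_\sigma\longrightarrow H^j\operatorname{Tr}(K').$$
Its image is of finite type by Proposition 6.1.2. Its kernel is a finite extension of subquotients of the modules $H_k(\operatorname{Kos};\widetilde M^{j+k-1}_\sigma)$ with $k\ge2$. These are Noetherian by induction.

So there is an equivariant submodule of finite type $M'\subset\widetilde M^j_\sigma$ such that $Q=\widetilde M^j_\sigma/M'$ satisfies $Q=\mathscr IQ$. By (6.1) and Lemma 6.2.1, $Q=0$. $\square$

**Proof of Theorem 1.** By 2.1.2, only the $\sigma$ considered in Section 5 can occur. We use ascending induction on $j$, which starts by Theorem 2.

The edge morphism $M^j_\sigma\to\widetilde M^j_\sigma$ of (6.1) has a Noetherian target, by Proposition 6.3.2. Its kernel is a finite extension of subquotients of the modules $M_\sigma^{j-1-i}\otimes W_i$ with $i\ge1$. These are Noetherian by induction. So $M^j_\sigma$ is of finite type. $\square$

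**Proof of Corollary 3.** (i) Only one summand $M^j_\sigma$ contributes to the fibre at $\rho$, and it is of finite type. If $\rho$ is semisimple, its orbit is closed. Restrict $M^j\otimes W$ to this orbit and take $\widehat G$-invariants.

(ii) The $\mathscr H_u$-finite vectors of $M^j_\sigma$ form an $\mathscr A$-submodule. It is of finite type by Theorem 1 and 2.1.2. Take the annihilator in $\mathscr H_u$ of a finite set of generators. $\square$
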